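\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}
\newenvironment{proof}[1][Proof]{\medskip\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}

\title{\bf Bounds on Acceptance Probabilities of Shallow Circuits under Limited Independence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
How much independence among the input bits determines, to within $\eps$, the acceptance probability of a circuit of depth $d$ and size $m$? The known sufficient amount is $(\log m)^{3d+O(1)}\log(1/\eps)$, while the known necessary amount is of order $(\log m)^{d-1}\log(1/\eps)$. This paper constructs outer bounds which show that $O_d((\log m)^{d-1}\log(m/\eps))$ suffices. This is optimal for polynomially small $\eps$. For DNF formulas of width $w$, a second construction gives $O(w(\log^2 w+\log(1/\eps)))$, which is the bound conjectured by Linial and Nisan for depth two, up to a factor $(\log\log m)^2$. It also yields a pseudorandom generator for polynomial-size DNF formulas with constant error and seed length $O(\log n\,(\log\log n)^3)$.
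\end{abstract}

\section{Introduction}

Distributions under which every small group of bits is uniform are a standard substitute for true randomness, because they can be generated from few random bits. They are specified only through their low-dimensional marginals, so the probability of an event involving many bits is in general only partially identified. The amount of independence needed to determine it approximately depends on the complexity of the event. For events computed by circuits of constant depth this question goes back to Linial and Nisan (1990), and the known upper and lower bounds differ by a factor of about three in the exponent. This paper removes that factor.

Formally, let $X\in\{-1,1\}^n$ have an unknown distribution $\pi$, whose marginals on any $k$ coordinates are uniform. The object of interest is $\E_\pi f(X)$, where $f:\{-1,1\}^n\to\{0,1\}$ is computed by a circuit of depth $d$ with $m$ gates. We say that $k$-wise independence \emph{$\eps$-fools} $f$ if
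\begin{equation}\label{fool}
|\E_\pi f-\E f|\le\eps
\end{equation}
for every such $\pi$, where $\E$ without a subscript refers to the uniform distribution. The problem is to find the smallest $k$ for which this holds for all such circuits.

Linial and Nisan (1990) conjectured that $k$ of order $(\log m)^{d-1}$ suffices for constant $\eps$. An example due to Mansour, reported in Luby and Veli\v{c}kovi\'c (1996), shows that order $(\log m)^{d-1}\log(1/\eps)$ is necessary. For depth two, Bazzi (2009) proved that $O(\log^2(m/\eps))$ suffices, and Razborov (2009) simplified the proof. Refinements by De, Etesami, Trevisan and Tulsiani (2010) and Tal (2017) lead to $O(\log m\log(m/\eps))$. For general depth, Braverman (2010) obtained $(\log(m/\eps))^{O(d^2)}$. Tal (2017) reduced the exponent to $3d+O(1)$, and Harsha and Srinivasan (2019) obtained $(\log m)^{3d+O(1)}\log(1/\eps)$. These are the best bounds that we know of; see Hatami and Hoza (2024) for a survey.

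Our approach resembles the treatment of partially identified average effects in Pakel and Weidner (2026). Instead of optimizing over the unknown distribution of a latent variable, they construct two statistics whose conditional means enclose the target at \emph{every} value of that variable. The unconditional means are identified and are therefore valid outer bounds. They also observe that a candidate which violates the pointwise constraints can be repaired by adding its largest violation. Here the latent variable is $X$, and the observation is a random set of $k$ coordinates together with the values of $X$ on it. The conditional means of statistics of this observation are exactly the polynomials of degree at most $k$. We therefore look for such polynomials with $L\le f\le U$ everywhere.\footnote{In the present setting these are known as sandwiching polynomials. Their use, and their equivalence to \eqref{fool} by linear programming duality, predate the econometric work; see Bazzi (2009) and Benjamini, Gurel-Gurevich and Peled (2012).} Our candidate is a truncated Fourier expansion of $f$. A constant repair would be far too large, so we repair it with a polynomial that dominates the violation at each point and has a small mean.

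We obtain three results. Firstly,
\[
k=(Cd)^d(\log m)^{d-1}\log(m/\eps)
\]
suffices at every depth, where $C$ is an absolute constant. For fixed $d$ and polynomially small $\eps$, this matches the lower bound up to a constant. Secondly, for depth two we replace $\log(m/\eps)$ by $\log(1/\eps)+(\log\log m)^2$. At constant error this lowers Bazzi's $\log^2 m$ to $\log m\,(\log\log m)^2$. Thirdly, the bound functions for depth two have small Fourier coefficients. They give a pseudorandom generator for polynomial-size formulas whose seed length at constant error is $O(\log n\,(\log\log n)^3)$. The generator of De et al.\ (2010) has seed length $O(\log^2 n\log\log n)$ in this regime.

The construction differs from earlier ones in two ways. Braverman's argument, on which the later results for general depth build, multiplies an $L^2$ approximation by a polynomial with a very large maximum. We never use a maximum norm. We show instead that multiplication by a shallow circuit nearly preserves low degree, by proving a switching lemma under weights that are squares of polynomials. For depth two, earlier arguments add up an error for each term of the formula. We construct a single sum of squares that controls all terms at once.

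Section~\ref{sec:bounds} sets up the problem and states the main theorems, and Section~\ref{sec:constr} constructs the bounds. Section~\ref{sec:disc} compares them with the identified set. Section~\ref{sec:approx} allows the marginals to be only approximately uniform, and Section~\ref{sec:concl} concludes. Proofs are in the Appendix.

\section{Bounds on acceptance probabilities}\label{sec:bounds}

Every $g:\{-1,1\}^n\to\mathbb R$ has a unique expansion $g=\sum_S\widehat g(S)\chi_S$, where $\chi_S(x)=\prod_{i\in S}x_i$. Its degree is the largest $|S|$ with $\widehat g(S)\ne0$. We write $\|g\|^2=\E g^2$, and we let $g^{\le s}$ and $g^{>s}$ be the parts of the expansion with $|S|\le s$ and $|S|>s$. Thus $\|g^{>s}\|$ is the distance from $g$ to the polynomials of degree at most $s$. Logarithms are to base two, $C$ and $C_1$ are absolute constants, and $0<\eps\le1/2$. We consider two classes of functions.

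\begin{example}\label{ex:circ}
A \emph{circuit} is an acyclic network of AND and OR gates of unbounded fan-in, whose inputs are literals or constants. Its size is the number of gates. Its depth is the largest number of gates on a path from an input to the output. If $f$ is computed by a circuit, then $1-f$ is computed by one of the same size and depth.
\end{example}

\begin{example}\label{ex:dnf}
A \emph{term} is a conjunction of literals on distinct variables, and a \emph{DNF} is a disjunction of terms. It has width $w$ if each term involves at most $w$ variables. By complementation, all our results for DNFs also hold for CNFs.
\end{example}

We call polynomials $L$ and $U$ \emph{bound functions for $f$ with gap $\eps$} if
\begin{equation}\label{cond}
L(x)\le f(x)\le U(x)\quad\text{for all }x\in\{-1,1\}^n,\qquad\text{and}\qquad \E(U-L)\le\eps .
\end{equation}

\begin{assumption}\label{ass:k}
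$\E_\pi\chi_S=0$ for all $S$ with $1\le|S|\le k$.
\end{assumption}

Assumption~\ref{ass:k} is equivalent to $k$-wise independence with uniform marginals, and it leaves $\pi$ otherwise unrestricted. If $L$ and $U$ have degree at most $k$, it implies
\[
\E L=\E_\pi L\le\E_\pi f\le\E_\pi U=\E U .
\]
The same interval contains $\E f$, so \eqref{fool} follows.

\begin{theorem}\label{th:circ}
Let $f$ be computed by a circuit of depth at most $d\ge1$ and size at most $m\ge2$. Then $f$ has bound functions with gap $\eps$ and degree at most
\[
k=(Cd)^d(\log m)^{d-1}\log(m/\eps).
\]
In particular, \eqref{fool} holds under Assumption~\ref{ass:k} with this $k$.
\end{theorem}

\begin{theorem}\label{th:dnf}
A DNF has bound functions with gap $\eps$ and degree at most
\begin{enumerate}
\item[(i)] $Cw\,[\log^2(2w)+\log(1/\eps)]$, if it has width $w\ge1$;
\item[(ii)] $C\log m\,[(\log\log m)^2+\log(1/\eps)]$, if it has at most $m\ge4$ terms.
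\end{enumerate}
\end{theorem}

Neither theorem involves $n$, and part (i) of Theorem~\ref{th:dnf} does not involve the number of terms.\footnote{Earlier bounds in terms of width alone rest on the sparsification of Gopalan, Meka and Reingold (2013), and are at least quadratic in $w$.}

\section{Construction of the bounds}\label{sec:constr}

\subsection{Repairing an approximate solution}

Let $Q$ be a polynomial that is close to $f$ in mean square. Suppose that a second polynomial $H$ satisfies
\begin{equation}\label{H}
(f-Q)^2\le H\quad\text{everywhere},\qquad \E H\le\eps^2/4 .
\end{equation}
Since $\sqrt H\le\eps/4+H/\eps$, the functions
\begin{equation}\label{LU}
L=Q-\frac\eps4-\frac H\eps,\qquad U=Q+\frac\eps4+\frac H\eps
\end{equation}
satisfy \eqref{cond}. Moreover, because $f$ is binary,
\begin{equation}\label{split}
(f-Q)^2=f\,(1-Q)^2+(1-f)\,Q^2 .
\end{equation}
Both summands have the form $gR^2$, with $g$ a circuit and $R$ a polynomial, and both have a small mean. The task is thus to dominate such a product by a low-degree polynomial whose mean is still small.

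\subsection{Circuits of arbitrary depth}

A \emph{restriction} $\rho$ fixes some variables and leaves the others free. We write $g_\rho$ for the induced function of the free variables. A \emph{$p$-random} restriction leaves each variable free with probability $p$ and otherwise gives it a uniform value, independently across variables. The \emph{selector} of an ordered list of terms maps $x$ to the index of the first true term, or to $0$ if there is none. Its width is the width of the list.

\begin{lemma}\label{lem:switch}
Let $w\ge1$ and $\ell\ge0$ be integers, and let $I_1,\dots,I_M$ be selectors of width $w$, with $M\le2^{\ell+1}$. Let $\Delta(\rho)$ be the least depth of a decision tree on the free variables of $\rho$ such that, at each leaf, every restricted $I_i$ has a decision tree of depth at most $\ell$. Let $\rho$ be $p$-random with $p=1/(1728w)$. Then, for every polynomial $R$ of degree at most $s$ and every real $t\ge0$,
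\[
\E_\rho\big[\mathbf 1\{\Delta(\rho)>t\}\,\|R_\rho\|^2\big]\le2\cdot4^{-t}\,e^{s/w}\,\|R\|^2 .
\]
\end{lemma}

For $R=1$ this is a form of the multi-switching lemma of Impagliazzo, Matthews and Paturi (2012) and H\aa stad (2014). Our proof builds on the encoding argument of Razborov (1995). The new feature is the weight. Although $R^2$ may be concentrated on a set of probability $2^{-s}$, it costs only $e^{s/w}$. The reason is that the encoding need not record the positions of the variables along which $R$ is differentiated.

Now fix $m\ge2$ and $d\ge1$, let $\ell=\lceil\log m\rceil$, and for an integer $u\ge\ell$ define
\begin{equation}\label{K}
K(s)=C_1d\,s+C_1^d\,\ell^{\,d-1}u,\qquad \delta=3\cdot4^d\,2^{-u},
\end{equation}
where $C_1\ge2$ is sufficiently large.

\begin{lemma}\label{lem:band}
Let $f$ be computed by a circuit of depth at most $d$ and size at most $m$. Then $\|(fR)^{>K(s)}\|^2\le\delta\|R\|^2$ for every polynomial $R$ of degree at most $s$.
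\end{lemma}

The case $R=1$ is a Fourier tail bound of the kind proved by Linial, Mansour and Nisan (1993) and Tal (2017). What matters here is that the coefficient of $s$ in \eqref{K} does not depend on $m$. The lemma can therefore be applied once per layer without accumulating further powers of $\log m$. Write $K^{(j)}$ for the $j$-th iterate of $K$.

\begin{lemma}\label{lem:major}
Let $g$ be computed by a circuit of depth at most $j\le d$, size at most $m$ and fan-in at most $r$. For every polynomial $R$ of degree at most $s$ there is a polynomial $P$ of degree at most $2K^{(j)}(s)+1$ such that $P\ge gR^2$ everywhere and
\[
\E P\le[5(r+1)^2]^j\,\big(\E[gR^2]+\delta\|R\|^2\big).
\]
\end{lemma}

At an OR gate the proof uses the union bound. At an AND gate it splits $R$ according to the first input that fails, a decomposition taken from Bazzi (2009) and Razborov (2009). Lemma~\ref{lem:band} replaces each piece by a polynomial, and this leaves problems of the same form one layer further down.

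\subsection{Formulas of depth two}\label{sec:two}

Lemma~\ref{lem:major} loses a power of the fan-in, which is the source of the factor $\log(m/\eps)$ in Theorem~\ref{th:circ}. For DNFs this loss can be avoided. For $\xi:\mathbb Z\to\mathbb R$ let $\nabla\xi(s)=\xi(s-1)-\xi(s)$. For sets of variables $W$ and $B$ define
\[
M_{\xi,W}\,h=\sum_S\xi(|S\setminus W|)\,\widehat h(S)\chi_S,
\qquad
M_\xi^B\,h=\sum_{S\supseteq B}(\nabla^{|B|}\xi)(|S|)\,\widehat h(S)\chi_S .
\]
The operator $M_{\xi,W}$ acts separately on each subcube obtained by fixing the variables in $W$. On that subcube it multiplies the component of degree $j$ by $\xi(j)$. Since $\xi(s-j)=\sum_i\binom ji\nabla^i\xi(s)$, we have
\begin{equation}\label{newton}
M_{\xi,W}=\sum_{B\subseteq W}M_\xi^B .
\end{equation}
The summands on the right depend on $B$ but not on $W$, so one sum of squares can dominate the left side for all small $W$. We use the weights $\lambda_j=2^{j+1}\binom wj$, $0\le j\le w$, which satisfy
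\begin{equation}\label{lam}
\sum_{B\subseteq W}\lambda_{|B|}^{-1}\le1\qquad\text{whenever }|W|\le w .
\end{equation}

\begin{lemma}\label{lem:cut}
Let $N\ge64w(1+\ln w)^2$ be an integer and let $s_0=\lfloor N/4\rfloor$. There is $\varphi:\mathbb Z\to[0,1]$ with $\varphi(s)=1$ for $s\le s_0$ and $\varphi(s)=0$ for $s>3N/4$, such that for both $\xi=\varphi$ and $\xi=1-\varphi$,
\begin{equation}\label{cut}
\sum_{j=0}^w\lambda_j\binom sj\big(\nabla^j\xi(s)\big)^2\le4\qquad\text{for all }s\ge0 .
\end{equation}
\end{lemma}

The cutoff is a repeated average over intervals, as in H\"ormander (1983, Theorem~1.3.5). The lengths of the intervals form a harmonic sum, which accounts for the factor $\log^2(2w)$ in Theorem~\ref{th:dnf}.

\section{Further discussion of the bounds}\label{sec:disc}

\subsection{An illustrative example}

The following is the example of Mansour mentioned in the introduction. Take $q$ disjoint blocks of $s$ variables, and let $f=1$ if the product of the variables in every block is $+1$. Then $\E f=2^{-q}$. Let $\pi$ be uniform on the points at which the product of all $qs$ variables is $-1$. This distribution is $(qs-1)$-wise independent, and $\E_\pi f=0$. Hence \eqref{fool} with $\eps<2^{-q}$ requires $k\ge qs$.

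Put $q=\lceil\log(1/\eps)\rceil-1$, with $\eps\le1/4$. For $s=w$, the function $1-f$ is a DNF of width $w$, so order $w\log(1/\eps)$ is necessary in Theorem~\ref{th:dnf}(i). Next fix $d\ge2$ and let $m$ be large. A product of $s=\lfloor c_d(\log m)^{d-1}\rfloor$ variables, for a suitable $c_d>0$, has a circuit of depth $d$ and size at most $\sqrt m$ with an AND gate on top (H\aa stad, 1986). Merging the top gates shows that order $(\log m)^{d-1}\log(1/\eps)$ is necessary in Theorem~\ref{th:circ} whenever $\eps\ge2^{-\sqrt m}$.

\subsection{Comparison to the identified set}

For a particular $f$, the interval $[\E L,\E U]$ may be wider than the identified set for $\E_\pi f$. In the worst case over circuits, however, the example shows that little is lost. For fixed $d\ge2$, fixed $c>0$ and $2^{-\sqrt m}\le\eps\le m^{-c}$, the least $k$ that $\eps$-fools all circuits of depth $d$ and size $m$ is
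\[
\Theta\big((\log m)^{d-1}\log(1/\eps)\big).
\]
For $d=2$ the same holds in the larger range $2^{-\sqrt m}\le\eps\le2^{-(\log\log m)^2}$.

We do not prove the conjecture of Linial and Nisan in its literal constant-error form. In that regime our upper bound exceeds the lower bound by a factor $(\log\log m)^2$ when $d=2$, and by a factor $\log m$ when $d\ge3$.

\section{Accounting for approximate independence}\label{sec:approx}

The pointwise inequalities in \eqref{cond} hold whatever $\pi$ is. If Assumption~\ref{ass:k} holds only approximately, the resulting error is controlled by the Fourier coefficients of $L$ and $U$. As in De et al.\ (2010), we bound these by the restriction method of Mansour (1995).

\begin{theorem}\label{th:prg}
Let $f$ be a DNF of width $w$, and let $k=\lceil Cw[\log^2(2w)+\log(1/\eps)]\rceil$. If $|\E_\pi\chi_S|\le(2w)^{-Ck}$ for all $1\le|S|\le k$, then $|\E_\pi f-\E f|\le2\eps$. Consequently, there are explicit pseudorandom generators with error $\eps$ and seed length
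\begin{enumerate}
\item[(i)] $O\big(w\log(2w)\,[\log^2(2w)+\log(1/\eps)]+\log\log n\big)$ for DNFs of width $w$;
\item[(ii)] $O\big(\log m\,\log\log m\,[(\log\log m)^2+\log(1/\eps)]+\log\log n\big)$ for DNFs with at most $m\ge4$ terms, when $\eps\ge1/m$.
\end{enumerate}
\end{theorem}

The generators themselves are the small-bias spaces of Naor and Naor (1993). Only their analysis is new.

\section{Conclusion}\label{sec:concl}

We have constructed outer bounds on the acceptance probability of a shallow circuit by repairing its Fourier truncation pointwise. They determine the independence needed at every fixed depth, up to a constant, when the error is polynomially small. At depth two they determine it up to a factor $(\log\log m)^2$ for larger errors as well, and they give generators with nearly logarithmic seed length at constant error. Two questions remain open: whether the factor $\log^2(2w)$ in Theorem~\ref{th:dnf} is necessary, and whether the construction of Section~\ref{sec:two} extends to greater depth.

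\appendix
\section{Mathematical appendix}

We use the following standard identities for a $p$-random restriction (Linial, Mansour and Nisan, 1993). For every $g$ and every real $J\ge0$,
\begin{equation}\label{res}
\begin{gathered}
\E_\rho\|g_\rho\|^2=\|g\|^2,\qquad \E_\rho\,\widehat{g_\rho}(S)=p^{|S|}\,\widehat g(S),\\
\E_\rho\|(g_\rho)^{>J}\|^2=\sum_S\widehat g(S)^2\,\Pr\{\mathrm{Bin}(|S|,p)>J\}.
\end{gathered}
\end{equation}
Here $\widehat{g_\rho}(S)=0$ unless all variables in $S$ are free. Also $\Pr\{\mathrm{Bin}(s,p)\ge\lfloor sp\rfloor\}\ge1/2$ (Kaas and Buhrman, 1980), and therefore
\begin{equation}\label{undo}
\|g^{>(J+1)/p}\|^2\le2\,\E_\rho\|(g_\rho)^{>J}\|^2 .
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:switch}]
\underline{Part (i): a witness.} Fix $\rho$ with $\Delta(\rho)>t$. We construct, in stages, restrictions $\rho_0=\rho,\rho_1,\dots$ and disjoint sets $A_1,A_2,\dots$ of variables that are free in $\rho$. Writing $a_j=|A_1|+\dots+|A_j|$, we maintain $\Delta(\rho_j)>t-a_j$, and we stop as soon as $a_j>t$.

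Suppose that $a_{j-1}\le t$. Then $\Delta(\rho_{j-1})>0$, so some selector $I_{i_j}$ has no decision tree of depth at most $\ell$ under $\rho_{j-1}$. This selector is computed by the following procedure. Find the first term that is not falsified by the current restriction. If there is none, or if it has no free variable, stop. Otherwise query all its free variables, add the answers to the current restriction, and repeat.

Some run of the procedure queries more than $\ell$ variables. Fix such a run, let $A_j$ be the set of queried variables, and let $\tau$ record the answers. The set $A_j$ is a union of nonempty \emph{blocks} $V$, each consisting of the free variables of a term $T_V$ at the moment when that term was chosen.

The quantity $\Delta(\rho_{j-1})$ is at most $|A_j|$ plus the largest value of $\Delta$ after an assignment to $A_j$. Hence some assignment $\omega$ to $A_j$ extends $\rho_{j-1}$ to a restriction $\rho_j$ with $\Delta(\rho_j)>t-a_j$. This completes stage $j$.

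At the end, let $A=\bigcup_jA_j$ and $a=|A|>t$. There are at most $a/(\ell+1)$ stages. Let $\sigma$ be the assignment to $A$ that satisfies, on each block $V$, the corresponding literals of $T_V$. Let $\rho'$ be the extension of $\rho$ by $\sigma$. All these choices are fixed once for each $\rho$.

\medskip
\underline{Part (ii): counting.} Fix a restriction $\rho'$, a set $B$ and an integer $a$. We claim that at most $48^aw^{a-|B|}$ restrictions $\rho$ lead to this $\rho'$ with $|A|=a$ and $B\subseteq A$.

List the variables of $A$ block by block, in increasing order within each block. For each variable record its values under $\tau$ and $\omega$, and whether it belongs to $B$. Record also whether it ends a stage, ends a block but not a stage, or does neither. This gives at most $24^a$ possibilities. Record the indices $i_j$, which gives at most $M^{a/(\ell+1)}\le2^a$ possibilities. Finally, for each variable \emph{outside} $B$, record its position in its term $T_V$. This gives at most $w^{a-|B|}$ possibilities.

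To see that the record determines $\rho$, suppose that all blocks before a block $V$ of stage $j$ have been recovered. Overwrite $\rho'$ by $\omega$ on the earlier stages, and by $\tau$ on the earlier blocks of stage $j$. The result extends the restriction that was current when $V$ was chosen, and it agrees with $\sigma$ on $V$. It therefore makes $T_V$ true and makes all earlier terms in the list of $I_{i_j}$ false. This identifies $T_V$.

The recorded positions now give $V\setminus B$. All variables of $B$ are free in $\rho$, so $V\cap B$ consists of the variables of $T_V$ that lie in $B$ and in no earlier block. Thus $V$ is recovered. In the end we know $A$, and hence $\rho$.

\medskip
\underline{Part (iii): weights.} Let $\partial_BR=\sum_{S\supseteq B}\widehat R(S)\chi_{S\setminus B}$, and let $y$ denote the free variables of $\rho'$. Taylor's formula for a multilinear polynomial gives
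\[
R_\rho(x_A,y)=\sum_{B\subseteq A}\ \prod_{i\in B}(x_i-\sigma_i)\cdot(\partial_BR)_{\rho'}(y).
\]
Since $\E(x_i-\sigma_i)^2=2$, the triangle and Cauchy--Schwarz inequalities yield
\[
\|R_\rho\|^2\le\Big(\sum_{B\subseteq A}2^{|B|/2}\|(\partial_BR)_{\rho'}\|\Big)^2\le3^a\sum_{B\subseteq A}\|(\partial_BR)_{\rho'}\|^2 .
\]
Moreover, $\Pr(\rho)=[2p/(1-p)]^a\Pr(\rho')\le(3p)^a\Pr(\rho')$. Combining these bounds with Part (ii), we obtain
\begin{align*}
\E_\rho\big[\mathbf 1\{\Delta(\rho)>t\}\|R_\rho\|^2\big]
&\le\sum_{a>t}(432\,pw)^a\sum_Bw^{-|B|}\sum_{\rho'}\Pr(\rho')\,\|(\partial_BR)_{\rho'}\|^2\\
&=\sum_{a>t}4^{-a}\sum_Bw^{-|B|}\|\partial_BR\|^2\\
&=\sum_{a>t}4^{-a}\sum_S(1+1/w)^{|S|}\,\widehat R(S)^2 .
\end{align*}
The last expression is at most $2\cdot4^{-t}e^{s/w}\|R\|^2$, as stated.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:band}]
For $0\le j\le d$ and $1\le w\le\ell$, let $\mathcal C(j,w)$ be the class of functions computed by circuits of depth at most $j$ and size at most $m$ whose inputs are decision trees of depth at most $w$. Put $c=1728$, $\alpha_0=\beta_0=1$, $\gamma_0=0$, and
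\[
\alpha_j=c+(1+1/d)\alpha_{j-1},\qquad
\beta_j=c\,(2+d\alpha_{j-1}+\beta_{j-1}),\qquad
\gamma_j=4\gamma_{j-1}+8 .
\]
We show by induction on $j$ that, for $f\in\mathcal C(j,w)$ and $R$ of degree at most $s$,
\begin{equation}\label{ind}
\big\|(fR)^{>\alpha_js+\beta_jw\ell^{j-1}u}\big\|^2\le\gamma_j2^{-u}\|R\|^2 .
\end{equation}
Since $\alpha_d\le e(1+cd)$, $\beta_d\le C_1^d$ for large $C_1$, and $\gamma_d\le3\cdot4^d$, the lemma is the case $j=d$, $w=1$.

For $j=0$, the product $fR$ has degree at most $s+w\le s+wu/\ell$, so \eqref{ind} holds. Now let $j\ge1$, and consider the gates all of whose inputs are trees. Such an OR gate is a DNF of width $w$, formed from the accepting paths of the trees. Such an AND gate is the negation of a DNF of width $w$, formed from the rejecting paths. Each is therefore a function of a selector of width $w$.

Apply Lemma~\ref{lem:switch} to these at most $m\le2^\ell$ selectors, with $p=1/(cw)$ and $t=s/w+u$. This gives
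\begin{equation}\label{bad}
\E_\rho\big[\mathbf 1\{\Delta(\rho)>t\}\|R_\rho\|^2\big]\le2\cdot2^{-u}\|R\|^2 .
\end{equation}
Next let $s_1=(1+1/d)ps+du$. Since $e^{1/d}-1\le1/d+1/d^2$, Markov's inequality gives, for $|S|\le s$,
\[
\Pr\{\mathrm{Bin}(|S|,p)>s_1\}\le\exp\big\{ps(e^{1/d}-1)-s_1/d\big\}\le e^{-u}.
\]
By \eqref{res}, it follows that
\begin{equation}\label{Rtail}
\E_\rho\|(R_\rho)^{>s_1}\|^2\le2^{-u}\|R\|^2 .
\end{equation}

Suppose that $\Delta(\rho)\le t$, and let $R'=(R_\rho)^{\le s_1}$. Take a tree of depth at most $t$ as in the definition of $\Delta$. At each leaf $v$, the bottom gates can be replaced by decision trees of depth at most $\ell$. The restriction $f_v$ of $f_\rho$ therefore belongs to $\mathcal C(j-1,\ell)$, and the restriction $R'_v$ has degree at most $s_1$. By induction there is a polynomial $Y_v$ of degree at most $\alpha_{j-1}s_1+\beta_{j-1}\ell^{j-1}u$ with
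\[
\|f_vR'_v-Y_v\|^2\le\gamma_{j-1}2^{-u}\|R'_v\|^2 .
\]
Let $Y=\sum_v\mathbf 1_vY_v$, where $\mathbf 1_v$ is the indicator of reaching $v$. Its degree is at most
\[
J=t+\alpha_{j-1}s_1+\beta_{j-1}\ell^{j-1}u .
\]
Averaging over the leaves gives $\|f_\rho R'-Y\|^2\le\gamma_{j-1}2^{-u}\|R_\rho\|^2$. As $|f|\le1$, we conclude that
\[
\|(f_\rho R_\rho)^{>J}\|^2\le2\|(R_\rho)^{>s_1}\|^2+2\gamma_{j-1}2^{-u}\|R_\rho\|^2 .
\]
If instead $\Delta(\rho)>t$, the left side is at most $\|R_\rho\|^2$. Using \eqref{undo}, \eqref{bad} and \eqref{Rtail}, we obtain
\[
\|(fR)^{>(J+1)/p}\|^2\le2\,(2+2+2\gamma_{j-1})\,2^{-u}\|R\|^2=\gamma_j2^{-u}\|R\|^2 .
\]
Finally,
\[
\frac{J+1}p=\alpha_js+cw\big(u+1+d\alpha_{j-1}u+\beta_{j-1}\ell^{j-1}u\big)\le\alpha_js+\beta_jw\ell^{j-1}u,
\]
which proves \eqref{ind}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:major}]
Write $\Lambda=5(r+1)^2$. We use induction on $j$. If $g$ is a literal or a constant, take $P=gR^2$. Otherwise let $g_1,\dots,g_q$, with $q\le r$, be the inputs of the output gate. They have depth at most $j-1$.

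Suppose that the output gate is an OR. Let $P_i\ge g_iR^2$ be given by induction, and put $P=\sum_iP_i$. Then $P\ge gR^2$. Since $g_i\le g$, we have $\E P\le r\Lambda^{j-1}(\E[gR^2]+\delta\|R\|^2)$, which suffices.

Suppose that the output gate is an AND. Let $G_0=1$ and $G_i=g_1\cdots g_i$. Each $G_i$ is computed by a circuit of depth at most $d$ and size at most $m$. Define
\[
Q_0=(gR)^{\le K(s)},\qquad Q_i=\big((G_{i-1}-G_i)R\big)^{\le K(s)},\quad 1\le i\le q .
\]
Then $\sum_{i=0}^qQ_i=R^{\le K(s)}=R$. Also $\|Q_0\|^2\le\E[gR^2]$ and $\|Q_i\|\le\|R\|$. Because $g_i(G_{i-1}-G_i)=0$, Lemma~\ref{lem:band} gives, for $i\ge1$,
\[
\E[g_iQ_i^2]\le\big\|\big((G_{i-1}-G_i)R\big)^{>K(s)}\big\|^2\le4\delta\|R\|^2 .
\]
By induction there are polynomials $P_i\ge g_iQ_i^2$, of degree at most $2K^{(j)}(s)+1$, with $\E P_i\le5\Lambda^{j-1}\delta\|R\|^2$. Put
\[
P=(r+1)\Big(Q_0^2+\sum_{i=1}^qP_i\Big).
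\]
This polynomial is nonnegative. At a point where $g=1$, all $g_i$ equal one, so $P\ge(r+1)\sum_{i=0}^qQ_i^2\ge R^2$ by the Cauchy--Schwarz inequality. Hence $P\ge gR^2$ everywhere. Finally,
\[
\E P\le(r+1)\E[gR^2]+5r(r+1)\Lambda^{j-1}\delta\|R\|^2\le\Lambda^j\big(\E[gR^2]+\delta\|R\|^2\big),
\]
as stated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:circ}]
\underline{Part (i): reducing the fan-in.} Let $w_0=\lceil\log(4m/\eps)\rceil$. We may delete repeated inputs, and replace any gate that has complementary literals among its inputs by its constant value. Now replace each gate that has more than $w_0$ literal inputs by $0$ if it is an AND, and by $1$ if it is an OR. Call the resulting function $f'$.

For each replaced gate choose $w_0$ of its literals. Consider the event that they are all true (for an AND) or all false (for an OR), and let $\Sigma$ be the sum of the indicators of these events. Then $\Sigma$ has degree at most $w_0$, and
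\begin{equation}\label{trim}
|f-f'|\le\Sigma,\qquad\E\Sigma\le m2^{-w_0}\le\eps/4 .
\end{equation}
If $L',U'$ are bound functions for $f'$ with gap $\eps/2$, then $L'-\Sigma$ and $U'+\Sigma$ are bound functions for $f$ with gap $\eps$. The circuit for $f'$ has fan-in at most $r=m+w_0$.

\medskip
\underline{Part (ii): the repair.} Let $Q=(f')^{\le K(0)}$. Then $\|Q\|\le1$ and $\|1-Q\|\le1$, and Lemma~\ref{lem:band} gives $\|f'-Q\|^2\le\delta$. Apply Lemma~\ref{lem:major} to both summands of \eqref{split}, with $f'$ in place of $f$, and add the results. This gives a polynomial $H\ge(f'-Q)^2$ with $\E H\le3\delta\Lambda^d$, where $\Lambda=5(r+1)^2$.

Choose the smallest integer $u\ge\ell$ for which $3\delta\Lambda^d\le\eps^2/16$. Then $u=O(d\log(m/\eps))$, and \eqref{H} holds for $f'$ with $\eps/2$ in place of $\eps$. The bound functions \eqref{LU} have degree at most
\[
2K^{(d+1)}(0)+1\le4(C_1d)^d\,C_1^d\,\ell^{\,d-1}u+1 .
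\]
For sufficiently large $C$, both this number and $w_0$ are at most $(Cd)^d(\log m)^{d-1}\log(m/\eps)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cut}]
For $1\le i\le w$ let $b_i=\lceil4\sqrt{wN}/i\rceil$, and let $\eta_i$ be the uniform distribution on $\{0,\dots,b_i-1\}$. Define the convolution
\[
\varphi=\mathbf 1_{(-\infty,s_0]}*\eta_1*\cdots*\eta_w .
\]
We have $\sum_i(b_i-1)\le4\sqrt{wN}(1+\ln w)\le N/2$. Hence $\varphi$ takes values in $[0,1]$, equals one for $s\le s_0$, and vanishes for $s>3N/4$.

The sequence $\nabla\eta_i$ has $\ell^1$ norm $2/b_i$. Applying one difference to each of $\eta_1,\dots,\eta_j$ gives
\begin{equation}\label{deriv}
|\nabla^j\varphi|\le\prod_{i\le j}\frac2{b_i}\le\frac{j!}{(4wN)^{j/2}},\qquad 1\le j\le w .
\end{equation}
Since $w\le N/4$, these differences vanish for $s>N$. For $1\le j\le w$, the $j$-th summand in \eqref{cut} is therefore at most
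\[
2^{j+1}\,\frac{w^j}{j!}\,\frac{N^j}{j!}\,\frac{(j!)^2}{(4wN)^j}=2^{1-j}.
\]
The summand for $j=0$ is at most $2$, and \eqref{cut} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:dnf}]
\underline{Part (i).} Let $T_1,T_2,\dots$ be the terms of $f$, let $W_i$ be the set of variables of $T_i$, and let $I$ be the selector. Put $D_i=\mathbf 1\{I=i\}$ for $i\ge1$, so that $f=\sum_iD_i$. Let $p=1/(1728w)$, and let $N$ be the smallest integer such that
\[
N\ge64w(1+\ln w)^2\qquad\text{and}\qquad p\lfloor N/4\rfloor\ge6+\log(1/\eps).
\]
Then $N=O(w[\log^2(2w)+\log(1/\eps)])$. Take $s_0$ and $\varphi$ from Lemma~\ref{lem:cut}, and let $Q=f^{\le s_0}$. All sums over $B$ below are restricted to $|B|\le w$.

\emph{A tail bound.} Define $F_B=\sum_{i:\,W_i\supseteq B}D_i$. Each $F_B$ is a function of $I$, and \eqref{lam} gives $\sum_BF_B(x)^2/\lambda_{|B|}\le1$ for all $x$. Apply Lemma~\ref{lem:switch} to $I$ alone, with $\ell=0$ and $R=1$. In this case $\Delta(\rho)$ is the decision tree depth of $I_\rho$, and
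\begin{equation}\label{single}
\Pr\{\Delta(\rho)>t\}\le2\cdot4^{-t}.
\end{equation}
If $\Delta(\rho)\le t$, then every $(F_B)_\rho$ has degree at most $t$. Using \eqref{undo} with $J=t=ps_0-1$, we obtain
\begin{equation}\label{Ftail}
\sum_B\frac{\|F_B^{>s_0}\|^2}{\lambda_{|B|}}\le2\Pr\{\Delta(\rho)>t\}\le16\cdot4^{-ps_0}\le\theta,
\qquad\text{where }\theta=\frac{\eps^2}{256}.
\end{equation}
Since $F_\emptyset=f$ and $\lambda_0=2$, this implies $\|f-Q\|^2\le2\theta$.

\emph{The first summand of \eqref{split}.} Let $h=f(1-Q)$, so that $\|h\|^2\le2\theta$, and define
\[
P=\sum_B\lambda_{|B|}\,(M_\varphi^Bh)^2 .
\]
This is a nonnegative polynomial of degree at most $2N$. By Parseval's identity and \eqref{cut},
\[
\E P=\sum_S\widehat h(S)^2\sum_{j=0}^w\lambda_j\binom{|S|}j\big(\nabla^j\varphi(|S|)\big)^2\le4\|h\|^2\le8\theta .
\]
Suppose that $f(x)=1$, and choose $i$ with $T_i(x)=1$. On the subcube where $T_i$ is true, $h$ coincides with $1-Q$, which has degree at most $s_0$. Hence $(M_{\varphi,W_i}h)(x)=1-Q(x)$. By \eqref{newton}, \eqref{lam} and the Cauchy--Schwarz inequality,
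\[
(1-Q(x))^2=\Big(\sum_{B\subseteq W_i}(M_\varphi^Bh)(x)\Big)^2\le P(x).
\]
Thus $P\ge f(1-Q)^2$ everywhere.

\emph{The second summand of \eqref{split}.} Define
\[
Z=\sum_iM_{\varphi,W_i}D_i ,
\]
which is a smoothed version of the approximation used by Razborov (2009). Its degree is at most $3N/4+w\le N$. The function $D_i$ vanishes wherever $T_i$ is false, and $M_{\varphi,W_i}$ acts within the subcubes obtained by fixing $W_i$. So $Z$ vanishes wherever $f$ does, and $(Q-Z)^2\ge(1-f)Q^2$ everywhere.

Let $\psi=1-\varphi$. By \eqref{newton},
\[
f-Z=\sum_iM_{\psi,W_i}D_i=\sum_BM_\psi^BF_B .
\]
The Fourier coefficient of this function at $S$ is $\sum_{B\subseteq S}(\nabla^{|B|}\psi)(|S|)\,\widehat{F_B}(S)$. It is zero if $|S|\le s_0$. Otherwise, by the Cauchy--Schwarz inequality and \eqref{cut}, its square is at most $4\sum_B\widehat{F_B}(S)^2/\lambda_{|B|}$. Summing over $S$ and using \eqref{Ftail} gives $\|f-Z\|^2\le4\theta$. Therefore $\E(Q-Z)^2\le12\theta$.

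It follows that $H=P+(Q-Z)^2$ satisfies $H\ge(f-Q)^2$ and $\E H\le20\theta\le\eps^2/4$. The bound functions \eqref{LU} have degree at most $2N$, which proves (i).

\medskip
\underline{Part (ii).} If $\eps<1/m$, apply Theorem~\ref{th:circ} with $d=2$ and $m+1$ gates. If $\eps\ge1/m$, delete all terms with more than $w_0=\lceil\log(4m/\eps)\rceil=O(\log m)$ variables. As in \eqref{trim}, the change in $f$ is dominated by a sum $\Sigma$ of at most $m$ terms of width $w_0$. Apply part (i) to the remaining formula with gap $\eps/2$, then subtract $\Sigma$ from the lower bound function and add it to the upper one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:prg}]
We keep the notation of the previous proof, and write $\|g\|_A=\sum_S|\widehat g(S)|$. This norm is submultiplicative, and the indicator of a subcube has norm one. A decision tree of depth $\Delta(\rho)$ has at most $2^{\Delta(\rho)}$ leaves, so $\sum_i\|(D_i)_\rho\|_A\le2^{\Delta(\rho)}$. By \eqref{res} and \eqref{single},
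\[
\sum_i\sum_Sp^{|S|}|\widehat{D_i}(S)|\le\E_\rho2^{\Delta(\rho)}=1+\sum_{t\ge0}2^t\Pr\{\Delta(\rho)>t\}\le5 .
\]
Hence $\|Q\|_A$ and $\|Z\|_A$ are at most $5p^{-N}$, and $\|f^{\le2N}\|_A\le5p^{-2N}$.

The part $h^{\le N}$ of $h=f(1-Q)$ involves $f$ only through $f^{\le2N}$. Therefore $\|h^{\le N}\|_A\le5p^{-2N}(1+5p^{-N})$. By \eqref{deriv}, we have $|\nabla^j\varphi|\le1$ for $j\le w$, and so $\sum_B\|M_\varphi^Bh\|_A\le2^N\|h^{\le N}\|_A$. Also $\lambda_j\le2\cdot3^w$ and $1/\eps\le2^N$. Together these bounds show that $\|L\|_A$ and $\|U\|_A$ are at most $(2w)^{O(N)}$.

For sufficiently large $C$ we have $k\ge2N$, and the assumption on $\pi$ then gives $|\E_\pi L-\E L|\le\eps$ and $|\E_\pi U-\E U|\le\eps$. By \eqref{cond}, $|\E_\pi f-\E f|\le2\eps$.

Naor and Naor (1993) construct an explicit distribution with $|\E_\pi\chi_S|\le b$ for all $1\le|S|\le k$, using $O(\log(1/b)+\log k+\log\log n)$ random bits. Taking $b=(2w)^{-Ck}$ and rescaling $\eps$ proves (i). For (ii), use $w=w_0=O(\log m)$ and the correction $\Sigma$ from the previous proof. It has degree at most $w_0$ and satisfies $\|\Sigma\|_A\le m\le2^{w_0}$, so the same norm bounds apply.
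\end{proof}

\section*{References}
\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
\item Bazzi, L. (2009). Polylogarithmic independence can fool DNF formulas. \emph{SIAM Journal on Computing} 38.
\item Benjamini, I., O. Gurel-Gurevich and R. Peled (2012). On $k$-wise independent distributions and Boolean functions. arXiv:1201.3261.
\item Braverman, M. (2010). Polylogarithmic independence fools AC$^0$ circuits. \emph{Journal of the ACM} 57.
\item De, A., O. Etesami, L. Trevisan and M. Tulsiani (2010). Improved pseudorandom generators for depth 2 circuits. \emph{Proceedings of APPROX--RANDOM}.
\item Gopalan, P., R. Meka and O. Reingold (2013). DNF sparsification and a faster deterministic counting algorithm. \emph{Computational Complexity} 22.
\item Harsha, P. and S. Srinivasan (2019). On polynomial approximations to AC$^0$. \emph{Random Structures and Algorithms} 54.
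\item H\aa stad, J. (1986). Almost optimal lower bounds for small depth circuits. \emph{Proceedings of STOC}.
\item H\aa stad, J. (2014). On the correlation of parity and small-depth circuits. \emph{SIAM Journal on Computing} 43.
\item Hatami, P. and W. Hoza (2024). Paradigms for unconditional pseudorandom generators. \emph{Foundations and Trends in Theoretical Computer Science} 16.
\item H\"ormander, L. (1983). \emph{The Analysis of Linear Partial Differential Operators I}. Springer.
\item Impagliazzo, R., W. Matthews and R. Paturi (2012). A satisfiability algorithm for AC$^0$. \emph{Proceedings of SODA}.
\item Kaas, R. and J. M. Buhrman (1980). Mean, median and mode in binomial distributions. \emph{Statistica Neerlandica} 34.
\item Linial, N., Y. Mansour and N. Nisan (1993). Constant depth circuits, Fourier transform, and learnability. \emph{Journal of the ACM} 40.
\item Linial, N. and N. Nisan (1990). Approximate inclusion-exclusion. \emph{Combinatorica} 10.
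\item Luby, M. and B. Veli\v{c}kovi\'c (1996). On deterministic approximation of DNF. \emph{Algorithmica} 16.
\item Mansour, Y. (1995). An $O(n^{\log\log n})$ learning algorithm for DNF under the uniform distribution. \emph{Journal of Computer and System Sciences} 50.
\item Naor, J. and M. Naor (1993). Small-bias probability spaces: efficient constructions and applications. \emph{SIAM Journal on Computing} 22.
\item Pakel, C. and M. Weidner (2026). Bounds on average effects in discrete choice panel data models. arXiv:2309.09299.
\item Razborov, A. (1995). Bounded arithmetic and lower bounds in Boolean complexity. In \emph{Feasible Mathematics II}. Birkh\"auser.
\item Razborov, A. (2009). A simple proof of Bazzi's theorem. \emph{ACM Transactions on Computation Theory} 1.
\item Tal, A. (2017). Tight bounds on the Fourier spectrum of AC$^0$. \emph{Proceedings of the Computational Complexity Conference}.
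\end{list}

\end{document}
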